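\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\baselineskip=17pt

\title{On the lattices of a polynomial congruence}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $F$ be an irreducible binary form of degree at least three. The primitive solutions of $F(a,b) \equiv 0 \pmod q$ fall into lattices of determinant $q$. We prove that, as $q$ varies, these lattices become equidistributed in the space of unimodular lattices. We deduce an asymptotic formula for the average number of divisors of $F(a,b)$, $|a|, |b| \le X$, in an interval $(Q, 2Q]$, with $Q$ as large as $X^2(\log X)^{1-\epsilon}$. We also obtain the Gauss--Kuzmin law for the roots of a polynomial congruence, and a sharper form of Hooley's theorem on their distribution.
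\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a fixed integral binary form of degree $d \ge 3$, irreducible over $\mathbb Q$, and let $f(t) = F(t,1)$. The subject of this paper is the distribution of the lattices
\begin{equation}\label{eq1.1}
  L = \Z v + q\Z^2, \qquad v \in \Z^2 \text{ primitive}, \quad F(v) \equiv 0 \pmod q.
\end{equation}
Such a lattice has index $q(L) = q$ in $\Z^2$. We write $\cL(q)$ for the set of those of index $q$, $\rho(q)$ for their number, and $\cL$ for the union of the sets $\cL(q)$. Each root $\nu$ of $f$ modulo $q$ gives the lattice $L(q,\nu)$ with $v = (\nu,1)$, and there are no others when $q$ is coprime to the leading coefficient of $f$.

These lattices arise whenever one sieves the values of $F$ or counts their divisors. Consider the sum
\[
  S(X,Q) = \sum_{\substack{|a|, |b| \le X\\ (a,b) = 1}} \#\{ Q < q \le 2Q : q \mid F(a,b) \}.
\]
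Its expected value is
\[
  S_0(X,Q) = \frac{4X^2}{\zeta(2)} \sum_{Q < q \le 2Q} \frac{\rho(q)}{\psi(q)}, \qquad \psi(q) = q\prod_{p \mid q} \Big( 1 + \frac 1p \Big),
\]
which is asymptotic to a positive multiple of $X^2$. The lattice point arguments of Greaves \cite{Grea70, Grea71} and Daniel \cite{Dani99} give
\begin{equation}\label{eq1.2}
  S(X,Q) = S_0(X,Q) + O\big( (XQ^{1/2} + Q)(\log X)^C \big)
\end{equation}
for some constant $C$. This is the familiar level of distribution $X^2$ for binary forms. The power of the logarithm can be reduced, but the method requires $Q = o(X^2)$. When $Q \asymp X^2$, a typical lattice has only a bounded number of points in the square, and that number depends on the shape of the lattice. To pass $X^2$, one has to know how the shapes are distributed.

For $d = 3$ the difficulty can be avoided by switching to the complementary divisor, and Welsh \cite{Wels25} has proved equidistribution theorems for lattices related to cubic congruences by means of dynamics on $\SL_3(\Z) \backslash \SL_3(\R)$. For the form $a^4 + b^4$, Leung and Pandey \cite{LePa26} recently obtained a power saving in the divisor problem. To our knowledge, both the distribution of the shapes and the range $Q \gg X^2$ have remained open for general forms of degree $d \ge 4$. The theorems of Hooley \cite{Hool64} and of Kowalski and Soundararajan \cite{KoSo21} hold in every degree, but they describe the solutions of a congruence on the scale $q$, whereas the shape of $L$ is decided on the scale $q^{1/2}$. Our first result determines the distribution of the shapes in every degree.

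Let $G = \SL_2(\R)$ act on row vectors, and let $\|\cdot\|$ be the operator norm. Let $\cX = \SL_2(\Z) \backslash G$ be the space of unimodular lattices in $\R^2$, with its invariant probability measure, and put $[L] = (\det L)^{-1/2}L$. A function $\Phi$ on $\cX$, or on another space on which $G$ acts, is \emph{$W$-Lipschitz} if $|\Phi(yu) - \Phi(y)| \le W\|u - I\|$ for all $y$ and all $u \in G$. A function $w$ on $\cL$ is \emph{multiplicative} if $w(L \cap L') = w(L)w(L')$ whenever $q(L)$ and $q(L')$ are coprime.

\begin{theorem}\label{th1}
  Let $A > 0$ and $\epsilon > 0$ be fixed, and let $Q$ be large. Suppose that $w$ is multiplicative, that $\Phi : \cX \to \mathbb C$ is $(\log Q)^A$-Lipschitz, and that $|w|, |\Phi| \le 1$. Then, uniformly for $g \in G$ with $\|g\| \le Q^{1/2-\epsilon}$,
  \[
    \sum_{q \le Q} \sum_{L \in \cL(q)} w(L) \Big( \Phi([L]g) - \int_{\cX} \Phi \Big) \ll Q(\log Q)^{-1+\epsilon}.
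  \]
\end{theorem}

The number of lattices with $q \le Q$ is of order $Q$, so the case $w = 1$ shows that they are equidistributed. Taking for $w$ the indicator function of the lattices $L(q,\nu)$, we find that the points $(\nu + i)/q$ are equidistributed on the modular surface. The hypothesis $d \ge 3$ is necessary: for $F = a^2 + b^2$, every $[L]$ is a rotation of $\Z^2$. The exponent $1/2$ is also sharp, since $L$ contains the vector $(q,0)$. Unlike Hooley's theorem, the result does not depend on the congruence having several roots. For instance, it remains nontrivial for $f(t) = t^3 - 2$ and moduli composed of odd primes $p \equiv 2 \pmod 3$, where the root is unique.

Our second theorem extends \eqref{eq1.2} beyond $X^2$.

\begin{theorem}\label{th2}
  Let $\epsilon > 0$ be fixed, let $X$ be large, and let $Q \ge X$. Then
  \[
    S(X,Q) = S_0(X,Q) + O\big( (X^2 + Q)(\log X)^{-1+\epsilon} \big).
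  \]
  In particular, $S(X,Q) \sim S_0(X,Q)$ when $X \le Q \le X^2(\log X)^{1-\epsilon}$.
\end{theorem}

The uniformity in $g$ in Theorem \ref{th1} allows us to follow almost the whole continued fraction of $\nu/q$. Let $n_k(\alpha)$ be the number of partial quotients of the rational number $\alpha$ that are at least $k$, so that $n_1(\alpha)$ is the length of the expansion. Heilbronn \cite{Heil69} found the mean length over all fractions with a given denominator $q$, and the typical behavior is known for large sets of numerators \cite{DaSh18, DKMS24}. Here there is, on average, a bounded number of numerators for each $q$.

\begin{theorem}\label{th3}
  Let $k \ge 1$ be a fixed integer, and let $c_k = 12\pi^{-2}\log(1 + 1/k)$. Then, as $Q \to \infty$,
  \[
    \sum_{q \le Q} \sum_{\substack{0 \le \nu < q\\ q \mid f(\nu)}} \big| n_k(\nu/q) - c_k\log q \big| = o(Q\log Q).
  \]
\end{theorem}

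The method also applies to the fractions $\nu/q$ themselves. In their Weyl sums, Hooley \cite{Hool64} saved essentially the power $(d - \sqrt d)/d!$ of the logarithm. We obtain a saving that does not deteriorate with the degree. As usual, $e(t) = e^{2\pi it}$.

\begin{theorem}\label{th4}
  Let $\epsilon > 0$ be fixed, let $Q$ be large, and let $h$ be an integer with $1 \le h \le \log Q$. Then
  \[
    \sum_{q \le Q} \sum_{\substack{0 \le \nu < q\\ q \mid f(\nu)}} e(h\nu/q) \ll Q(\log Q)^{-1+\epsilon}.
  \]
\end{theorem}

The proof of Theorem \ref{th1} follows the plan of Linnik's ergodic method \cite{Linn68}, in which a weak upper bound for the distribution is upgraded to equidistribution. The upper bound, in \S\ref{s3}, comes from the pair counting of Gallagher's larger sieve \cite{Gall71} and from the spectral gap of the Hecke operators. The upgrade, in \S\ref{s4}, comes from averaging over small prime factors of $q$; such factors are also exploited in \cite{Hool64} and \cite{MaRa16}. The closest precedent for the method is Hille's work \cite{Hill26} on the pair correlation of $\xi n^2$, which combines Hecke averages on congruence covers with a determinant estimate to treat sparse samples on closed horocycles. Lemma \ref{l2} below is a combination of the same kind, with the irreducibility of $F$ in place of a Diophantine condition.

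One expects the same equidistribution when $q$ is restricted to primes. Our argument says nothing about this, because it needs several prime factors. The prime moduli account for about $Q/\log Q$ lattices, so the exponent $-1$ in the theorems above is the limit of the method.

\section{Counting the lattices}
\label{s2}

We assume from now on that $0 < \epsilon < 1/2$ and write $\ell = \log Q$. Implied constants may depend on $F$ and on the fixed parameters. The letter $C$ denotes a constant depending only on $F$ and $\epsilon$, not always the same, and $p$ denotes a prime.

If $L \in \cL(q)$, then $\Z^2/L$ is cyclic and $q \mid F(v)$ for every $v \in L$. If $q' \mid q$, then $L + q'\Z^2 \in \cL(q')$. When $p^k \,\|\, q$, we call $L + p^k\Z^2$ the \emph{component} of $L$ at $p$. By the Chinese remainder theorem, $L$ is the intersection of its components, and these can be chosen independently. Thus $\rho$ is multiplicative. Since $F$ has nonzero discriminant, there is a constant $D \ge 2$ such that $\rho(p^k) \le D$ for all prime powers \cite[Theorem~54]{Nage64}.

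For all but finitely many $p$, the number $\rho(p)$ counts the prime ideals of norm $p$ in the field generated by a zero of $f$. Hence $\sum \rho(q)q^{-s}$ is the Dedekind zeta-function of that field times an Euler product that converges absolutely for $\operatorname{Re} s > 1/2$ and is positive at $s = 1$. The classical estimates for ideals and prime ideals give
\begin{equation}\label{eq2.1}
  \sum_{q \le x} \rho(q) = c_Fx + O(x^{1-c}), \qquad \sum_{p \le x} \frac{\rho(p)}p = \log\log x + O(1),
\end{equation}
with $c_F, c > 0$. The same reasoning, applied to $\rho(q)q/\psi(q)$, shows that $S_0(X,Q)/X^2$ has a positive limit as $Q \to \infty$. We shall also use the bound \cite[Theorem~01]{HaTe88}
\begin{equation}\label{eq2.2}
  \sum_{n \le x} \xi(n) \ll \frac x{\log x} \exp\Big( \sum_{p \le x} \frac{\xi(p)}p \Big) \qquad (x \ge 2),
\end{equation}
valid for nonnegative multiplicative functions $\xi$ that are bounded on prime powers.

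A lattice of determinant $q$ has at most
\begin{equation}\label{eq2.3}
  O(1 + T^2/q)
\end{equation}
pairwise non-parallel vectors of length at most $T$. To see this, order those in a half-plane by angle. Consecutive vectors then span non-overlapping triangles of area at least $q/2$.

Next, we count the lattices that contain a short vector. Let $\tau(n)$ be the number of positive divisors of $n$, and put $j_0 = 1 + \log_2 D$. For $0 \ne v \in \Z^2$ we have $F(v) \ne 0$, and
\begin{equation}\label{eq2.4}
  \#\{ L \in \cL : v \in L \} \le \sum_{q \mid F(v)} \rho(q) \le \tau(F(v))^{j_0}.
\end{equation}

\begin{lemma}\label{l1}
  Let $\mathcal E$ be an ellipse centered at the origin whose semi-axes satisfy $1 \le T_1 \le T_2 \le (2T_1)^{2/\epsilon}$. Then
  \[
    \sum_{0 \ne v \in \mathcal E \cap \Z^2} \tau(F(v))^{j_0} \ll T_1T_2(\log 2T_2)^C.
  \]
\end{lemma}

\begin{proof}
  For every $\theta > 0$, each integer $m \ge 1$ has a divisor $n \le m^{\theta}$ with $\tau(m) \ll \tau(n)^{C(\theta)}$; see \cite{Land89}. We apply this to $|F(v)|$, with $\theta$ so small that $n \ll T_1$. The ellipse is then covered by $O(T_1T_2/n^2)$ squares of side $n$. So the sum is
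  \[
    \ll T_1T_2 \sum_{n \ll T_1} \tau(n)^C\beta(n),
  \]
  where $\beta(n)$ is the proportion of $v$ modulo $n$ with $n \mid F(v)$. The function $\beta$ is multiplicative. Sorting $v$ by the power of $p$ that divides it, we get
  \[
    \beta(p^k) \le p^{-2\lceil k/d \rceil} + D\sum_{0 \le i < k/d} p^{-2i-(k-id)} \ll kp^{-2k/d}.
  \]
  The first inequality also gives $\beta(p) \ll p^{-1}$, and $\beta(p^k) \le \beta(p^2) \ll p^{-2}$ for $k \ge 2$. We bound the sum over $n$ by its Euler product, and the lemma follows.
\end{proof}

\section{Equidistribution: An upper bound}
\label{s3}

For squarefree $N$, let $\cX_N$ be the set of pairs $(\Lambda, \Lambda')$, where $\Lambda \in \cX$ and $\Lambda'$ is a sublattice of $\Lambda$ of index $N$. This is a cover of $\cX$ of degree $\psi(N)$, isomorphic to $\Gamma_0(N) \backslash G$, and we give it the invariant probability measure. For lattices $L' \subset L$ of any determinant, $[L, L']$ denotes the pair $(L, L')$ scaled by $(\det L)^{-1/2}$. When $p \nmid N$, the Hecke operator is
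\[
  T_p\Psi(\Lambda, \Lambda') = \frac 1{p+1} \sum_{\substack{\Lambda_1 \subset \Lambda\\ |\Lambda/\Lambda_1| = p}} \Psi([\Lambda_1, \Lambda_1 \cap \Lambda']).
\]
It commutes with the action of $G$. The bound of Gelbart and Jacquet \cite{GeJa78} towards the Ramanujan conjecture gives, uniformly in $N$,
\begin{equation}\label{eq3.1}
  \Big\| T_p\Psi - \int_{\cX_N} \Psi \Big\|_2 \le 2p^{-1/4}\|\Psi\|_2 \qquad (\Psi \in L^2(\cX_N)).
\end{equation}
(See \cite{ClOU01} for the passage from eigenvalues to operator norms.)

The next lemma says, roughly, that lattices whose index has a prime factor much larger than $N$ cannot concentrate on a small part of $\cX_N$.

\begin{lemma}\label{l2}
  Suppose that
  \[
    1 \le P \le Q^{\epsilon/10}, \qquad Q^{1-\epsilon/4} \le M \le Q, \qquad \|g\| \le Q^{1/2-\epsilon}.
  \]
  Let $N \le P^{1/40}$ be squarefree, and let $\Omega \in \cL(N)$. For $L \in \cL$ with $(q(L), N) = 1$, put $\bx(L) = [L, L \cap \Omega]g \in \cX_N$. If $\Psi$ is a $W$-Lipschitz function on $\cX_N$, with $|\Psi| \le 1 \le W$, then
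  \[
    \sum_{P < p \le 2P} \sum_{\Pi \in \cL(p)} \sum_{\substack{L \in \cL, \; q(L) \le M\\ (q(L), pN) = 1}} |\Psi(\bx(L \cap \Pi))| \ll PM\big( \ell^{1/2}\|\Psi\|_2 + W\ell^CP^{-1/40} \big).
  \]
\end{lemma}

\begin{proof}
Put $\eta = P^{-1/40}$. We may assume that $\eta$ is small, since otherwise the bound is trivial. Note that $\psi(N) \le N^2 \le \eta^{-2}$.

We first discard the lattices $L$ that contain a vector $v \ne 0$ with $|vg| \le \eta M^{1/2}$. These vectors lie in an ellipse whose semi-axes are between $Q^{\epsilon/2}$ and $Q$. By \eqref{eq2.4} and Lemma \ref{l1}, we discard $O(\eta^2M\ell^C)$ lattices, and their contribution is acceptable.

For each remaining $L$, the nonzero vectors of $[L]g$ have length at least $\eta$. Choosing a reduced basis, we obtain an integer matrix $B_L$ whose rows are a basis of $L$ and for which
\[
  h_L = q(L)^{-1/2}B_Lg \in G, \qquad \|h_L\| \le 2/\eta, \qquad \|B_L\| \ll Q^2.
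\]
We divide these lattices into classes. Two of them belong to the same class if the corresponding entries of their matrices $h_L$ lie in the same interval $[j\eta^2, (j+1)\eta^2)$, $j \in \Z$, and if they give the same sublattice
\[
  \Gamma = (L \cap \Omega)B_L^{-1}
\]
of index $N$ in $\Z^2$. The number of classes is $O(\eta^{-14})$, and hence $O(P)$.

Fix a class $\cC$, and let $h$ be one of its matrices $h_L$. Then $\|h^{-1}h_L - I\| \le 4\eta$ for all $L \in \cC$. For $\Pi \in \cL(p)$ and $p \nmid q(L)$, the lattice $\Delta = (L \cap \Pi)B_L^{-1}$ has index $p$ in $\Z^2$, and
\[
  \bx(L \cap \Pi) = [\Delta, \Delta \cap \Gamma]h_L.
\]
Let $n(\Pi, \Delta)$ be the number of $L \in \cC$ that give a particular $\Delta$. The contribution of $\cC$ is
\begin{equation}\label{eq3.2}
  \sum_{\Pi} \sum_{\Delta} n(\Pi, \Delta) \big| \Psi([\Delta, \Delta \cap \Gamma]h) \big| + O(|\cC|PW\eta).
\end{equation}

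We now apply the larger sieve. Suppose that distinct $L, L' \in \cC$ give the same $\Delta$ for $\Pi = \Z v + p\Z^2$. Modulo $p$, the lattice $\Delta$ is the line spanned by $vB_L^{-1}$, and also the line spanned by $vB_{L'}^{-1}$. Thus $v$ is an eigenvector modulo $p$ of the integer matrix $H = q(L)B_L^{-1}B_{L'}$. In other words, it is a zero modulo $p$ of the quadratic form
\[
  F_H(u) = \det(u, uH).
\]
This form vanishes identically only when $H$ is scalar. In that case $L'$ would be a rational multiple of $L$, which is impossible because the two lattices are distinct and both contain primitive vectors. Since $F$ is irreducible and $d \ge 3$, the resultant of $F$ and $F_H$ is therefore a nonzero integer of size $Q^{O(1)}$. It is divisible by $p$, because $v$ is a common zero of the two forms modulo $p$. So each pair $L \ne L'$ arises for only $O(\ell)$ lattices $\Pi$, and
\begin{equation}\label{eq3.3}
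  \sum_{\Pi} \sum_{\Delta} n(\Pi, \Delta)^2 \ll |\cC|P + |\cC|^2\ell.
\end{equation}

On the other hand, with $y = (\Z^2h, \Gamma h) \in \cX_N$, we have
\[
  \sum_{\Delta} \big| \Psi([\Delta, \Delta \cap \Gamma]h) \big|^2 = (p+1)\,T_p|\Psi|^2(y).
\]
Let $U = \{ u \in G : \|u - I\| \le \eta^3 \}$. If $u, u' \in U$ and $\gamma hu = hu'$ with $\gamma \in \SL_2(\Z)$, then $\|\gamma - I\| \ll \|h\|^2\eta^3 \ll \eta$, so $\gamma = I$. Hence $yU$ has measure $\gg \eta^9/\psi(N) \ge \eta^{11}$. The function $T_p|\Psi|^2$ is $2W$-Lipschitz. Averaging it over $yU$ and using \eqref{eq3.1} and Cauchy's inequality, we find that
\[
  T_p|\Psi|^2(y) = \|\Psi\|_2^2 + O\big( W\eta^3 + \eta^{-11/2}P^{-1/4} \big) = \|\Psi\|_2^2 + O(W\eta^2).
\]
Consequently,
\begin{equation}\label{eq3.4}
  \sum_{\Pi} \sum_{\Delta} \big| \Psi([\Delta, \Delta \cap \Gamma]h) \big|^2 \ll P^2\big( \|\Psi\|_2^2 + W\eta^2 \big).
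\end{equation}

By \eqref{eq3.3}, \eqref{eq3.4} and Cauchy's inequality, the expression \eqref{eq3.2} is
\[
  \ll P\big( (|\cC|P)^{1/2} + |\cC|\ell^{1/2} \big)\big( \|\Psi\|_2 + W\eta \big).
\]
We have $\sum_{\cC} |\cC| \ll M$ by \eqref{eq2.1}. As there are $O(P)$ classes, we also have $\sum_{\cC} (|\cC|P)^{1/2} \ll PM^{1/2} \le M$. Summing over the classes completes the proof.
\end{proof}

\section{Equidistribution: The regular lattices}
\label{s4}

In this section we show that, after a small set of lattices is removed, one can save any power of the logarithm. Theorem \ref{th1} is an immediate consequence of the following statement.

\begin{proposition}\label{p1}
  Let $A \ge 1$ be fixed, and let $R = \ell^{8A+16}$. There is a set of \emph{regular} lattices in $\cL$, defined in terms of their components at the primes $p > R$ only, with the following properties.
  \begin{enumerate}[\upshape (i)]
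    \item All but $O(Q\ell^{-1+\epsilon})$ of the lattices $L \in \cL$ with $q(L) \le Q$ are regular.
    \item Let $w$ and $w_0$ be functions on $\cL$, bounded by $1$, such that
    \[
      w(L \cap \Pi) = w(L)w_0(\Pi) \qquad (\Pi \in \cL(p), \; p > R, \; p \nmid q(L)).
    \]
    If $\Phi$ and $g$ are as in Theorem \ref{th1} and $x \le Q$, then
    \[
      \sum_{\substack{L \text{ \upshape regular}\\ q(L) \le x}} w(L) \Big( \Phi([L]g) - \int_{\cX} \Phi \Big) \ll Q\ell^{-A}.
    \]
  \end{enumerate}
\end{proposition}

We put
\[
  K = \lceil \ell^{\epsilon/4} \rceil, \qquad s = \lceil 8(A+2)/\epsilon \rceil, \qquad \delta = \ell^{-A}, \qquad Z = Q^{\epsilon/10},
\]
and cut $(R, \infty)$ into the intervals $I_j = (R(1+\delta)^j, R(1+\delta)^{j+1}]$, $j \ge 0$. For a prime $r > R$, let $r^-$ and $r^+$ be the endpoints of the interval that contains it. For each $j$, we distribute the lattices of $\cL$ with prime index in $I_j$ among at most $D$ families, so that no family contains two lattices of the same index. We then cut each family into \emph{blocks} of exactly $K$ lattices, with fewer than $K$ left over.

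Let $L \in \cL(q)$, and let $r_1 < \dots < r_t$ be the primes in $(R, Z]$ that divide $q$. We call $L$ regular if:
\begin{enumerate}[\upshape (a)]
  \item $q$ has at most one prime factor in each $I_j$, counted with multiplicity, and every component of $L$ at a prime factor $p > R$ belongs to a block;
  \item $t > s$ and $r_t \ge (r_s^+)^{K^2}$.
\end{enumerate}

We begin with part (i). By \eqref{eq2.1}, the number of lattices of index at most $Q$ that violate (a) is
\[
  \ll Q\Big( \frac 1R + \sum_j \Big( \sum_{p \in I_j, \, p \le Q} \frac 1p \Big)^2 + \sum_j \frac K{R(1+\delta)^j} \Big) \ll Q\Big( \delta\log\ell + \frac K{\delta R} \Big),
\]
which is acceptable. To deal with (b), put $z = \epsilon/4$. We apply \eqref{eq2.2} to the function $\rho(n)$ weighted by a factor $z$ for each prime in $(R, Z]$ that divides $n$. This shows that the number of lattices with $t \le s$ is
\[
  \ll z^{-s}Q\ell^{-1+z}\log R \ll Q\ell^{-1+\epsilon}.
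\]
Finally, suppose that (a) holds and $t > s$, but that (b) fails. Write $q = pn$ with $p = r_t$, and let $y = \max(R, p^{1/(2K^2)})$. Then $n$ has no prime factor in $(p, Z]$ and fewer than $s$ prime factors in $(R, y]$. We apply \eqref{eq2.2} again, with the weights $0$ and $z$ on these two ranges. Since $\log p/\log y \le 2K^2$, the number of such lattices is
\[
  \ll \sum_{p \le Z} \rho(p)\,z^{-s}\,\frac Q{p\ell}\,\ell^zK^2\log R \ll Q\ell^{-1+3\epsilon/4}(\log\ell)^2.
\]
This proves (i).

In part (ii), we replace $\Phi$ by $\frac 12(\Phi - \int\Phi)$ and so assume that $\int\Phi = 0$. A regular lattice can be written as
\[
  L = L_0 \cap \Pi_1 \cap \dots \cap \Pi_s,
\]
where $\Pi_i$ is its component at $r_i$ and $L_0$ is the intersection of its other components. Let $\cB_i$ be the block containing $\Pi_i$. If we replace the $\Pi_i$ by arbitrary members of the $\cB_i$, we obtain another regular lattice with the same $L_0$ and the same blocks. The regular lattices thus split into \emph{packets} of $K^s$ lattices each. Within a packet, the index varies by a factor of at most $(1+\delta)^s$. By \eqref{eq2.1}, the packets that have members on both sides of the cutoff $q(L) \le x$ contribute $O(\delta Q)$.

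To treat the complete packets, fix the blocks $\cB_1, \dots, \cB_s$. Their $sK$ members have distinct prime indices. Let $N$ be the product of these indices, and let $\Omega \in \cL(N)$ be the intersection of the members. By (a), $q(L_0)$ is coprime to $N$. For $r \mid N$ and a function $\Theta$ on $\cX$, define a function on $\cX_N$ by
\[
  \Theta_r(\Lambda, \Lambda') = \Theta([\Lambda' + r\Lambda]).
\]
Here $\Lambda' + r\Lambda$ is the unique lattice of index $r$ in $\Lambda$ that contains $\Lambda'$. Put
\[
  \Psi = K^{-s} \sum_{\Pi_1 \in \cB_1} \cdots \sum_{\Pi_s \in \cB_s} w_0(\Pi_1) \cdots w_0(\Pi_s)\,\Phi_{q(\Pi_1) \cdots q(\Pi_s)}.
\]
Then $\Psi$ is $\ell^A$-Lipschitz and $|\Psi| \le 1$. In the notation of Lemma \ref{l2}, the sum of $w(L)\Phi([L]g)$ over the packet of $L_0$ equals
\begin{equation}\label{eq4.1}
  K^sw(L_0)\Psi(\bx(L_0)).
\end{equation}

We claim that
\begin{equation}\label{eq4.2}
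  \|\Psi\|_2^2 \le K^{-s} + 2R^{-1/4}.
\end{equation}
Two different terms of $\Psi$ involve $\Phi_r$ and $\Phi_{r'}$ with $r \ne r'$. As $r$ and $r'$ each have $s$ prime factors, some prime $p > R$ divides $r$ but not $r'$. Given $\Lambda$, the sublattices $\Lambda' + p_1\Lambda$, for the primes $p_1 \mid N$, are independent and uniformly distributed. Averaging over $\Lambda' + p\Lambda$ leaves $\Phi_{r'}$ unchanged and turns $\Phi_r$ into $(T_p\Phi)_{r/p}$. The map $(\Lambda, \Lambda') \mapsto [\Lambda' + (r/p)\Lambda]$ commutes with $G$, and hence preserves the invariant measures. So \eqref{eq3.1}, with $N = 1$, gives
\[
  |\langle \Phi_r, \Phi_{r'} \rangle| \le \|T_p\Phi\|_2 \le 2R^{-1/4}.
\]
The diagonal terms contribute at most $K^{-s}$, and \eqref{eq4.2} follows.

By (b), we have $L_0 = L_1 \cap \Pi$, where $\Pi$ has prime index $p = r_t \nmid q(L_1)$ and $(r_s^+)^{K^2} \le p \le Z$. We split this range into $O(\ell)$ intervals $P < p \le 2P$, with $\frac 12(r_s^+)^{K^2} \le P \le Z$. For each of them,
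\[
  N \le (r_s^+)^{sK} \le (2P)^{s/K} \le P^{1/40},
\]
and $q(L_1) \le M$, where
\[
  M = \frac Q{Pr_1^- \cdots r_s^-} \ge Q^{1-\epsilon/4}.
\]
Moreover, $P \ge \frac 12R^{K^2}$ exceeds every fixed power of $\ell$. By \eqref{eq4.1}, \eqref{eq4.2} and Lemma \ref{l2}, the complete packets with the given blocks contribute
\begin{equation}\label{eq4.3}
  \ll \frac{K^sQ}{r_1^- \cdots r_s^-}\,\ell^{3/2}\big( K^{-s/2} + R^{-1/8} \big) \ll \frac{K^sQ\ell^{-A-1/2}}{r_1^- \cdots r_s^-}.
\end{equation}
Finally, we sum over the blocks. Since each block has $K$ members,
\begin{equation}\label{eq4.4}
  \sum_{\cB_1, \dots, \cB_s} \frac{K^s}{r_1^- \cdots r_s^-} \ll \Big( \sum_{p \le Z} \frac{\rho(p)}p \Big)^s \ll (\log\ell)^s.
\end{equation}
Part (ii) follows from \eqref{eq4.3} and \eqref{eq4.4}. This establishes Proposition \ref{p1}, and with it Theorem \ref{th1}.

\section{Divisors of $F(a,b)$}
\label{s5}

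Let $V(L)$ be the number of nonzero points of a lattice $L$ in the square $[-X, X]^2$, and let $V^*(L)$ count those that are primitive in $\Z^2$. A primitive vector $v$ with $q \mid F(v)$ lies in exactly one lattice of $\cL(q)$. Hence
\begin{equation}\label{eq5.1}
  S(X,Q) - S_0(X,Q) = \sum_{Q < q \le 2Q} \sum_{L \in \cL(q)} \Big( V^*(L) - \frac{4X^2}{\zeta(2)\psi(q)} \Big).
\end{equation}
We choose constants $B$, $B'$ and $A$ in this order, each large in terms of $F$, $\epsilon$ and the preceding ones, and put
\[
  E = \ell^B, \qquad \kappa = \ell^{-B'}, \qquad Y = XQ^{-1/2}.
\]
We use Proposition \ref{p1} with this $A$, with $g = I$, and with $2Q$ in place of $Q$. By \eqref{eq2.3}, each term of \eqref{eq5.1} is $O(1 + Y^2)$. So the irregular lattices contribute $O((X^2 + Q)\ell^{-1+\epsilon})$.

For the regular lattices, we use the identities
\[
  V^*(L) = \sum_{k \ge 1} \mu(k)V(L \cap k\Z^2), \qquad \frac 1{\zeta(2)\psi(q)} = \sum_{k \ge 1} \frac{\mu(k)(k,q)}{k^2q}.
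\]
By \eqref{eq2.4} and Lemma \ref{l1}, the terms with $k > E$ in the first identity contribute at most
\[
  \sum_{k > E} \tau(k^d)^{j_0} \sum_{0 < |u| \le 2X/k} \tau(F(u))^{j_0} \ll X^2E^{-1/2}\ell^C.
\]
In the second identity, these terms add up to $O(2^{\omega(q)}/(Eq))$. By \eqref{eq2.2}, their contribution to \eqref{eq5.1} is $O(X^2\ell/E)$. Both bounds are $O(X^2/\ell)$.

Now fix a squarefree $k \le E$ and a divisor $k_1$ of $k$, and consider the lattices $L \in \cL(q)$ with $(k,q) = k_1$. As $\Z^2/L$ is cyclic,
\[
  L \cap k\Z^2 = kL', \qquad L' = L + (q/k_1)\Z^2 \in \cL(q/k_1).
\]
Let $w(L')$ be the number of $L$ that give a particular $L'$. Then $w(L') \le D^{\omega(k)} \le E^C$, and $w(L')$ depends only on the components of $L'$ at the primes dividing $k$. Since $E \le R$, the weight $E^{-C}w$ is admissible in Proposition \ref{p1}, with $w_0 = 1$. For the same reason, $L$ is regular if and only if $L'$ is. It suffices to show that
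\begin{equation}\label{eq5.2}
  \sum_{\substack{L' \text{ regular}\\ Q < k_1q(L') \le 2Q}} w(L')\big( V(kL') - 4y^2 \big) \ll (X^2 + Q)E^{-2}\ell^{-1},
\end{equation}
where $y = y(L') = X/(kq(L')^{1/2}) \le Y$. Note that $V(kL')$ is the number of nonzero points of $[L']$ in $[-y, y]^2$.

We split the range of $q(L')$ into $O(1/\kappa)$ intervals, on each of which $y$ stays within a factor $1 + \kappa$ of some value $y_1$. For each interval, choose functions $\phi_{\pm} : \R^2 \to [0,1]$ that lie below and above the indicator functions of all the squares $[-y, y]^2$. We take them to be piecewise linear in $|v|_{\infty}/y_1$, with slopes $O(1/\kappa)$ and integrals $4y_1^2(1 + O(\kappa))$. Let $\lambda(\Lambda)$ be the length of a shortest nonzero vector of $\Lambda$. Let $\chi : \R \to [0,1]$ be a fixed Lipschitz function that is $0$ on $[0,1]$ and $1$ on $[2, \infty)$, and put
\[
  \Phi_{\pm}(\Lambda) = \chi(\lambda(\Lambda)/\kappa) \sum_{0 \ne v \in \Lambda} \phi_{\pm}(v).
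\]
A unimodular lattice $\Lambda$ has $O((1 + Y^2)/\lambda(\Lambda))$ points of length $O(Y)$. Hence $\Phi_{\pm} \ll (1 + Y^2)/\kappa$, and $\Phi_{\pm}$ has Lipschitz constant $O((1 + Y^2)/\kappa^2)$. The set of $\Lambda$ with $\lambda(\Lambda) \le t$ has measure $O(t^2)$, so Siegel's mean value theorem \cite{Sieg45} gives
\[
  \int_{\cX} \Phi_{\pm} = 4y^2 + O(\kappa(1 + Y^2)).
\]

We have $V(kL') \ge \Phi_-([L'])$ always, and $V(kL') \le \Phi_+([L'])$ unless $\lambda([L']) \le 2\kappa$. By \eqref{eq2.4}, Lemma \ref{l1} and a dyadic subdivision, the sum of $V(kL')$ over these exceptional lattices, in all the intervals together, is
\[
  \ll (1 + Y^2) \sum_{0 < |v| \le 3\kappa Q^{1/2}} \tau(F(v))^{j_0}\,\frac{Q^{1/2}}{|v|} \ll (X^2 + Q)\kappa\ell^C.
\]
We apply Proposition \ref{p1}(ii) to the functions $\Phi_{\pm}$, normalized to be bounded by $1$, on each of the $O(1/\kappa)$ intervals. Since $w \ge 0$, the left side of \eqref{eq5.2} is
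\[
  \ll E^C(X^2 + Q)\big( \kappa\ell^C + \kappa^{-2}\ell^{-A} \big).
\]
Our choice of $B'$ and $A$ now yields \eqref{eq5.2}. As $\ell \ge \log X$, Theorem \ref{th2} follows.

\section{Continued fractions}
\label{s6}

Call a point $(x,y)$ of a lattice $\Lambda$, with $y > 0$, \emph{minimal} if the rectangle $[-|x|, |x|] \times [-y, y]$ contains no points of $\Lambda$ other than $0$ and $\pm(x,y)$. We order the minimal points by their second coordinates. Let $\Theta(\Lambda)$ be the number of minimal points with $1 \le y < e$ that have a successor whose second coordinate is at least $ky$. By Minkowski's theorem, a minimal point of a unimodular lattice satisfies $|x|y \le 1$. So $\Theta$ is bounded on $\cX$, by \eqref{eq2.3}. It is locally constant near every lattice that has no nonzero point on the axes or on the lines $y = 1$ and $y = e$. In particular, it is continuous almost everywhere.

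The lattice $L(q,\nu)$ consists of the points $(b\nu - cq, b)$ with $b, c \in \Z$. Its minimal points correspond to the best approximations $c/b$ to $\nu/q$. Apart from $O(1)$ terms at the ends, these are the convergents of $\nu/q$, and the integral parts of the ratios of consecutive denominators are the partial quotients \cite{Khin64}. Diagonal matrices preserve minimality. Writing $g_j = \diag(e^j, e^{-j})$, we deduce that
\begin{equation}\label{eq6.1}
  n_k(\nu/q) = \sum_{|j| \le (\log q)/2} \Theta([L(q,\nu)]g_j) + O(1).
\end{equation}

Put
\[
  \Theta_J(\Lambda) = \frac 1J \sum_{0 \le j < J} \Theta(\Lambda g_j).
\]
If $\Lambda$ has no nonzero point on the axes, its minimal points $v_i = (x_i, y_i)$ satisfy $v_{i+1} = a_iv_i + v_{i-1}$, where $a_i = \lfloor y_{i+1}/y_i \rfloor$, and the $x_i$ alternate in sign. Thus $|x_0/x_1| = [a_1; a_2, \dots]$, and the $y_i$ are comparable to the denominators of the convergents of this number. For almost every $\Lambda$, the number $|x_0/x_1|$ obeys the theorems of Khinchin and L\'evy \cite{Khin64}: the partial quotients $a_i \ge k$ have frequency $\log_2(1 + 1/k)$, and $\log y_i \sim \pi^2i/(12\log 2)$. Therefore $\Theta_J \to c_k$ almost everywhere. By bounded convergence,
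\begin{equation}\label{eq6.2}
  \int_{\cX} |\Theta_J - c_k| \to 0 \qquad \text{as } J \to \infty.
\end{equation}

Fix $\epsilon > 0$. By \eqref{eq6.2}, and because $\Theta_J$ is bounded and continuous almost everywhere, we can fix $J$ and a bounded Lipschitz function $\Phi \ge |\Theta_J - c_k|$ with $\int\Phi \le \epsilon$. When $Q^{1-\epsilon} < q \le Q$, it follows from \eqref{eq6.1} that
\[
  |n_k(\nu/q) - c_k\log q| \le J \sum_{|i|J \le (1/2-\epsilon)\ell} \Phi([L(q,\nu)]g_{iJ}) + O(\epsilon\ell + J),
\]
where the implied constant is absolute. Here $\|g_{iJ}\| \le Q^{1/2-\epsilon}$. As $\Phi \ge 0$, we may sum over all the lattices in $\cL(q)$ and apply Theorem \ref{th1} for each $i$. The moduli $q \le Q^{1-\epsilon}$ contribute $O(Q^{1-\epsilon}\ell)$. Hence, for large $Q$, the sum in Theorem \ref{th3} is $O(\epsilon Q\ell)$, with an implied constant that depends only on $F$. Since $\epsilon$ is arbitrary, the theorem is proved.

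\section{Estimation of the Weyl sums}
\label{s7}

We identify a root $\nu$ modulo $q$ with the lattice $L(q,\nu)$, and use the packets of \S\ref{s4} with $A = 1$. For large $Q$, every lattice in $\cL$ of prime index $p > R$ comes from a root. So either all the members of a packet come from roots, or none do. The irregular lattices and the incomplete packets contribute $O(Q\ell^{-1+\epsilon})$ to the sum in Theorem \ref{th4}.

Fix the blocks and the range $P < p \le 2P$, and let $N$ and $M$ be as in \S\ref{s4}. Write
\[
  \Omega = L(N, \nu_N), \qquad \Pi = L(p, \nu_p), \qquad L_1 = L(m, \nu),
\]
with $0 \le \nu < m \le M$. Define $j_N$ modulo $N$ and $j_p$ modulo $p$ by
\[
  \nu + mj_N \equiv \nu_N \pmod N, \qquad \nu + mj_p \equiv \nu_p \pmod p.
\]
The members of the packet of $L_1 \cap \Pi$ have the indices $mpr$, where $r$ runs through $K^s$ distinct divisors of $N$. The corresponding root is $\nu + mj$, where $j \equiv j_p \pmod p$ and $j \equiv j_N \pmod r$. The mean of the exponentials over the packet is therefore $\sigma(p, j_N, j_p) + O(\ell/P)$, where
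\[
  \sigma(p, j_N, j_p) = K^{-s} \sum_r e\Big( \frac{hj_p\bar r}p \Big) e\Big( \frac{hj_N\bar p}r \Big)
\]
and the bars denote inverses modulo the respective denominators. Since $r \le N < p$ and $h < p$, the residues $h\bar r$ are distinct modulo $p$. By orthogonality,
\begin{equation}\label{eq7.1}
  \sum_{j \bmod p} |\sigma(p, j_N, j)|^2 = pK^{-s}.
\end{equation}

We divide the pairs $(m, \nu)$ into $N \le P$ classes according to the value of $j_N$. If two distinct pairs $(m, \nu)$ and $(m', \nu')$ give the same $j_p$ for some $\Pi$, then $(\nu_p, 1)$ is a zero modulo $p$ of the nonzero linear form
\[
  (m' - m)a + (\nu'm - \nu m')b.
\]
The resultant of this form and $F$ is a nonzero integer of size $Q^{O(1)}$, and it is divisible by $p$. So the analogue of \eqref{eq3.3} holds, with $j_p$ in place of $\Delta$. Using \eqref{eq7.1} instead of \eqref{eq3.4}, we conclude as in Lemma \ref{l2} that
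\[
  \sum_{P < p \le 2P} \sum_{\Pi \in \cL(p)} \sum_{(m, \nu)} |\sigma(p, j_N, j_p)| \ll PM\ell^{1/2}K^{-s/2}.
\]
The complete packets with the given blocks thus satisfy the bound \eqref{eq4.3}. Summing over the blocks by means of \eqref{eq4.4}, we obtain Theorem \ref{th4}.

\end{document}
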